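\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hm}{\dot H^{-1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\mart}{\rd\,\mathrm{mart}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Bounded vorticity by noise for 2D Euler equations]{Bounded vorticity by Kraichnan noise for 2D Euler equations with finite-energy or measure data}
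\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the 2D Euler equations on $\R^2$ with Kraichnan transport noise of regularity $\alpha\in(0,1)$. The initial vorticity is any element of $\dot H^{-1}$ or any finite signed measure. Both classes are supercritical for every $\alpha$.

We prove that every vanishing viscosity limit is a weak solution and that, after an almost surely finite time, its vorticity belongs to $L^2\cap L^\infty$, where pathwise uniqueness holds. If $\alpha<(\sqrt{17}-3)/2\approx0.56$, this time is zero for all data: point vortices, signed vortex sheets and arbitrary finite-energy flows acquire bounded vorticity instantly. For every $\alpha$, it is zero for a residual set of finite-energy data. We also show that a point vortex spreads at the Richardson rate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

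\section{Introduction}

This paper is about the stochastic Euler equations for the vorticity $\omega$ on $[0,\infty)\times\R^2$,
\begin{equation}\label{eq:main}
\rd\omega+u\cdot\nabla\omega\,\rd t+\sum_k\sigma_k\cdot\nabla\omega\circ\rd W^k=0,\qquad u=K*\omega .
\end{equation}
Here $K$ is the Biot--Savart kernel and the $W^k$ are independent Brownian motions. The divergence-free fields $\sigma_k$ have the Kraichnan covariance $Q(x-y)=\sum_k\sigma_k(x)\sigma_k(y)^\top$, where
\begin{equation}\label{eq:Q}
\widehat Q(n)=\lan n\ran^{-2-2\alpha}\Big(I-\frac{nn^\top}{|n|^2}\Big),\qquad 0<\alpha<1 .
\end{equation}
We show that this noise turns every finite-energy vorticity, and every finite measure, into a bounded function.

\medskip
\textbf{Background.} Without noise, the equations are well posed for bounded vorticity, by the theorem of Yudovich \cite{Yud}. Existence extends to much rougher data, such as the one-signed vortex sheets of Delort \cite{Del}. Uniqueness does not: see Vishik \cite{Vis} for the forced equations with $L^p$ vorticity, and the recent preprints \cite{Choi,HQSZ}. Transport by a measure-preserving flow cannot improve integrability, so a rough vorticity is not expected to reach the Yudovich class. With viscosity $\nu>0$, a measure becomes bounded instantly (Giga, Miyakawa and Osada \cite{GMO}), but the bound degenerates as $\nu\to0$.

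Coghi and Maurelli \cite{CM} found that the rough noise of Kraichnan \cite{Kra} changes the solution theory. They constructed weak solutions of \eqref{eq:main} for all $\omega_0\in\Hm$, with the additional regularity $L^2_t(H^{-\alpha})$. They also proved pathwise uniqueness for $L^p$ vorticity, for suitable $p$ and $\alpha<1/2$. Jiao and Luo \cite{JL} and Bagnara and Galeati \cite{BG} extended uniqueness up to the range $p\ge1/(1-\alpha)$, $0<\alpha<1$. This threshold comes from scaling. At small scales, \eqref{eq:main} is invariant in law under
\[
\omega(t,x)\mapsto\lambda^{2-2\alpha}\omega(\lambda^{2-2\alpha}t,\lambda x),
\]
see \cite[Remark 1.7]{BG}. This map preserves the $L^{1/(1-\alpha)}$ norm, while it multiplies the $\Hm$ norm and the total mass by $\lambda^{-2\alpha}$. Finite-energy data and measures are therefore supercritical for every $\alpha$: at small scales the nonlinear term can be much stronger than the noise.

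For passive scalars, the gain of regularity and integrability due to the noise is studied in \cite{GGM,DGP,Row}. For the nonlinear equation on the torus with $L^2$ vorticity, see Luo and Tang \cite{LT}. The closest result to ours is due to Galeati, Luongo and Pappalettera \cite{GLP}. They show that a vorticity in $L^r\cap L^p$, $1<r<2\le p$, becomes bounded instantly and uniformly in the viscosity, provided that $p\ge1/(1-\alpha)$. For supercritical $p>2$ they obtain a gain of Besov regularity, and they observe that their argument then gives no gain of integrability. For measure vorticity and smooth transport noise, we refer to Flandoli, Gubinelli and Priola \cite{FGP} (point vortices) and to Brze\'zniak and Maurelli \cite{BM} (non-negative $H^{-1}$ vorticity).

There is thus a wide gap between the class where solutions of \eqref{eq:main} are known to exist and the class where they are known to be unique. To our knowledge, it was open, for every value of $\alpha$, whether a general finite-energy solution ever reaches the second class.

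\medskip
\textbf{The main results.} We show that it does.

\begin{theorem}[Informal statement, see Theorems \ref{thm:existence}, \ref{thm:reg} and \ref{thm:uniq}]
Let $0<\alpha<1$, and let $\omega_0$ be in $\Hm$ or be a finite signed measure. Every vanishing viscosity limit $\omega$ solves \eqref{eq:main}, and there is an almost surely finite time $T_*$ such that
\[
\sup_{s\ge t}\|\omega_s\|_{L^2\cap L^\infty}<\infty\qquad\text{for all }t>T_* .
\]
Pathwise uniqueness holds after $T_*$.
\end{theorem}

\begin{theorem}[Informal statement, see Theorems \ref{thm:reg} and \ref{thm:generic}]
If
\[
0<\alpha<\alpha_*:=\frac{\sqrt{17}-3}{2}=0.5615\ldots,
\]
then $T_*=0$ almost surely for all such $\omega_0$, and $\|\omega_t\|_{L^\infty}$ is bounded by an explicit negative power of $t$ as $t\to0$. For every $0<\alpha<1$, $T_*=0$ almost surely for all $\omega_0$ in a dense $G_\delta$ subset of $\Hm$.
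\end{theorem}

The interval $(0,\alpha_*)$ contains all the indices in the uniqueness theorem of \cite{CM}. In this interval, vanishing viscosity solutions can branch only at the initial time. The estimates depend only on the initial energy, or only on the initial mass, and they are uniform in the viscosity. For measures, the existence statement also appears to be new, since both signs and atoms are allowed. Theorem \ref{thm:vortex} describes what happens to an atom: a point vortex of any circulation dissolves into a cloud whose mean square size is of order $t^{1/(1-\alpha)}$.

We do not know whether $T_*=0$ for all data when $\alpha\ge\alpha_*$, and we do not claim that $\alpha_*$ is sharp. We prove uniqueness from time zero only for generic data; the scaling above suggests that it fails in general. The results concern vanishing viscosity limits, not arbitrary weak solutions.

\medskip
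\textbf{Idea and strategy of the proof.} The starting point is the estimate of \cite{CM}: the noise dissipates the energy $\|\omega\|_{\Hm}^2$ at the rate $\|\omega\|_{H^{-\alpha}}^2$. The problem is supercritical, so we cannot repeat this estimate in stronger norms and treat the nonlinear term as an error. We use two other arguments.

The first one turns small energy into boundedness. We write $\omega=\zeta+\theta$, where both parts are transported by the full velocity and by the noise. We measure $\zeta$ in $L^2\cap L^\infty$, where transport does no harm. We measure $\theta$ in $\Hm$, where the self-interaction of $\theta$ cancels and only the strain produced by $\zeta$ remains. The noise damps the frequencies of $\theta$ above $N$ at the rate $N^{2-2\alpha}$. We move the frequencies below $N$ from $\theta$ to $\zeta$ at a comparable rate, and we let $N=N(t)$ diverge at a finite time. At that time $\theta$ has vanished, while the total amount added to $\zeta$ is finite. Since $\|\omega_t\|_{H^{-\alpha}}$ is small at some large time, this gives $T_*<\infty$.

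The conclusion is an analogue of the eventual regularity theorems of Leray \cite{Ler} and, for the supercritical SQG equation, of Silvestre \cite{Sil} and Dabkowski \cite{Dab}. The proof borrows from three known devices: the splitting of Calder\'on \cite{Cal}, the low-mode feedback of Azouani, Olson and Titi \cite{AOT}, and the diverging frequency cutoff of Lebeau and Robbiano \cite{LR}.

The second argument lowers the maximum of the vorticity. Suppose that $|\omega|\le\Lambda$, with $\Lambda$ large. Up to a logarithm, the noise dominates the drift below the length $r=\Lambda^{-1/(2-2\alpha)}$. These scales alone act on the truncation $(\omega-\Lambda/2)_+$ as a diffusivity $r^{2\alpha}$. On the other hand, the $H^{-\alpha}$ bound prevents the set $\{\omega>\Lambda/2\}$ from filling a ball of radius much larger than $\ell=\Lambda^{-1/(1+\alpha)}$. As in De Giorgi's method, this gives a Poincar\'e inequality for the truncation, which then decays on the time scale
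\[
\ell^2/r^{2\alpha}=\Lambda^{\frac{\alpha}{1-\alpha}-\frac2{1+\alpha}} .
\]
The first argument removes what is left of it. The exponent is negative exactly when $\alpha<\alpha_*$. In that case the times are summable over a geometric sequence of levels, and the maximum comes down from infinity.

Both arguments need the contribution of the noise to have a sign at all frequencies. We obtain this by writing it in terms of spherical means in $\R^4$.

\medskip
\textbf{Organization of the paper.} Section \ref{sec:setting} contains the definitions and the precise statements. Section \ref{sec:visc} introduces the viscous model and Section \ref{sec:energy} gives the energy estimates. The two arguments above occupy Sections \ref{sec:split} and \ref{sec:small}. We pass to the limit in Section \ref{sec:existence} and treat uniqueness in Section \ref{sec:uniq}. Three deterministic lemmas are proved in the Appendix.

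\medskip
\textbf{Notation.} We use $\hat f(n)=\int f(x)e^{-2\pi ix\cdot n}\rd x$ and $\lan n\ran=(1+|n|^2)^{1/2}$, and
\[
\|f\|_{H^s}^2=\int\lan n\ran^{2s}|\hat f|^2\rd n,\qquad\|f\|_{\Hm}^2=\int|n|^{-2}|\hat f|^2\rd n .
\]
The $L^p$ norm is $\|\cdot\|_p$, and $Y=L^2\cap L^\infty$ has the norm $\max\{\|\cdot\|_2,\|\cdot\|_\infty\}$. The space $\cM$ of finite signed measures carries the total variation norm. $P_N$ is the Fourier projection on $\{|n|\le N\}$. We have $K=\nabla^\perp G$ with $G=-\frac1{2\pi}\log|x|$ and $\nabla^\perp=(\partial_2,-\partial_1)$. We set
\[
\beta=\frac1{1-\alpha},\qquad a=2\beta+2 .
\]
The constants $c,C>0$ depend only on $\alpha$, unless we say otherwise. We write $\rd U\le V\rd t+\mart$ if $U-\int V\rd t$ is the sum of a continuous local martingale and a non-increasing process. We often use that a non-negative local supermartingale with integrable initial value is a supermartingale.

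\section{Setting and main results}\label{sec:setting}

\subsection{Weak solutions and vanishing viscosity solutions}

We take the fields $\sigma_k\in H^{1+\alpha}$ constructed in \cite[Section 2]{CM}. With $\kappa=\pi/(4\alpha)$, it is shown there that
\begin{equation}\label{eq:noise}
Q(0)=2\kappa I,\qquad|Q(0)-Q(x)|\le C|x|^{2\alpha},\qquad\sum_k\lan F,\sigma_k\ran^2\le\|F\|_{H^{-1-\alpha}}^2
\end{equation}
for vector fields $F$. Throughout, $\cX$ stands for either $\Hm$ or $\cM$. Both embed continuously in $H^{-1-\alpha}$.

\begin{definition}\label{def:weak}
A weak solution of \eqref{eq:main} with datum $\omega_0\in\cX$ consists of a filtered probability space with the usual conditions, independent Brownian motions $W^k$, and an adapted process $\omega$ with the following properties. Almost surely, $\omega\in C([0,\infty);H^{-4})$, $\sup_t\|\omega_t\|_\cX<\infty$, and $u=K*\omega\in L^2([0,T]\times B_R)$ for all $T,R$. Moreover, for all $t$,
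\[
\omega_t=\omega_0-\int_0^t\curl\diverg(u_s\otimes u_s)\,\rd s-\sum_k\int_0^t\diverg(\sigma_k\omega_s)\,\rd W^k_s+\kappa\int_0^t\Delta\omega_s\,\rd s
\]
when tested against any $\varphi\in C_c^\infty(\R^2)$.
\end{definition}

The stochastic term makes sense because, if $\varphi$ is supported in $B_R$, then \eqref{eq:noise} and $\omega=\curl u$ give
\begin{equation}\label{eq:integrand}
\sum_k\lan\omega,\sigma_k\cdot\nabla\varphi\ran^2\le\|\omega\nabla\varphi\|_{H^{-1}}^2\le C_\varphi\|u\|_{L^2(B_R)}^2 .
\end{equation}

For $\nu>0$ and a deterministic $\omega_0\in L^1\cap L^\infty$, the equation
\begin{equation}\label{eq:NS}
\rd\omega+u\cdot\nabla\omega\,\rd t+\sum_k\sigma_k\cdot\nabla\omega\,\rd W^k=(\kappa+\nu)\Delta\omega\,\rd t,\qquad u=K*\omega,
\end{equation}
is well posed, see Lemma \ref{lem:visc}. We call its solution a \emph{viscous solution of size $M$} if $\|\omega_0\|_\cX\le M$.

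\begin{definition}\label{def:vv}
An approximation of $\omega_0\in\cX$ of size $M$ is a sequence $\omega^j$ of viscous solutions of size $M$, with $\nu_j\to0$ and $\omega^j_0\to\omega_0$. The convergence is strong if $\cX=\Hm$ and weak-$*$ if $\cX=\cM$. A vanishing viscosity solution of size $M$ is a weak solution such that $(\omega,(W^k)_k)$ is the limit in law of a subsequence of such $(\omega^j,(W^k)_k)$ in $C([0,\infty);H^{-5}_{loc})\times C([0,\infty))^{\mathbb N}$.
\end{definition}

No relation between $\nu_j$ and $\omega_0^j$ is required. Every $\omega_0\in\cX$ has approximations, by mollification and truncation (of the velocity, if $\cX=\Hm$).

\subsection{The existence result}

\begin{theorem}\label{thm:existence}
Let $0<\alpha<1$ and $\omega_0\in\cX$. The laws of any approximation of $\omega_0$ are tight, and every limit point is the law of a weak solution with datum $\omega_0$.
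\end{theorem}

For $\cX=\Hm$ this is the existence theorem of \cite{CM}, with a different approximation.

\subsection{The regularization result}

For a weak solution we set
\[
T_*=\inf\Big\{t>0:\ \sup_{s\ge t}\|\omega_s\|_Y<\infty\Big\}.
\]
For $\alpha<\alpha_*$, that is for $\alpha^2+3\alpha<2$, we set
\[
\gamma_\alpha=\frac{(1-\alpha)(2+\alpha)}{2-3\alpha-\alpha^2}>1 .
\]

\begin{theorem}\label{thm:reg}
Let $\omega$ be a vanishing viscosity solution of size $M$.
\begin{enumerate}[(i)]
\item Let $0<\alpha<1$. For all $t>0$ and $0<\Lambda\le1$,
\begin{equation}\label{eq:eventual}
P\Big\{\sup_{s\ge t}\|\omega_s\|_Y>\Lambda\Big\}\le\frac{CM}{\Lambda\,(1\wedge t)^{\beta}}\Big(\frac{(1+M)\log(2+t+1/t)}{t}\Big)^{1/2}.
\end{equation}
In particular, almost surely, $T_*<\infty$ and $\|\omega_t\|_Y\to0$ as $t\to\infty$.
\item Let $0<\alpha<\alpha_*$ and $\gamma>\gamma_\alpha$. There are $\delta=\delta(\alpha,\gamma)>0$ and $C=C(\alpha,\gamma,M)$ such that, for $0<t\le1$,
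\begin{equation}\label{eq:instant}
P\Big\{\sup_{s\ge t}\|\omega_s\|_\infty>t^{-\gamma}\Big\}+P\Big\{\sup_{s\ge t}\|\omega_s\|_2>t^{-a\gamma}\Big\}\le Ct^\delta .
\end{equation}
In particular, almost surely, $T_*=0$ and $\|\omega_t\|_\infty=O(t^{-\gamma})$ as $t\to0$.
\end{enumerate}
Both estimates also hold for all viscous solutions of size $M$, with the same constants.
\end{theorem}

\begin{theorem}\label{thm:vortex}
Let $0<\alpha<1$ and $M>0$. Approximate $\omega_0=M\delta_0$ by data $M\rho_j$, where the $\rho_j$ are bounded probability densities with $\int|x|^2\rho_j\to0$. Let $\omega$ be a resulting vanishing viscosity solution. For each $0<t\le1$, $\mu_t=\omega_t/M$ is almost surely a probability measure without atoms, and
\[
c(\alpha,M)\,t^{1/(1-\alpha)}\le\E\iint|x-y|^2\mu_t(\rd x)\mu_t(\rd y)\le C(\alpha)\,t^{1/(1-\alpha)} .
\]
\end{theorem}

\begin{remark}
The upper bound implies that $\|\mu_t\|_\infty\ge ct^{-\beta}$ with probability at least $1/2$. Hence \eqref{eq:instant} is false for $\gamma<\beta$. Note that $\gamma_\alpha=\beta+O(\alpha^2)$ as $\alpha\to0$.
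\end{remark}

\subsection{The uniqueness results}

\begin{theorem}\label{thm:uniq}
Let $0<\alpha<1$ and $t_0>0$. Let $\omega^1,\omega^2$ be weak solutions on the same filtered space, with the same Brownian motions, and let $T_*^1,T_*^2$ be their regularization times. Then $\omega^1=\omega^2$ on $[t_0,\infty)$, almost surely on the event $\{T_*^1\vee T_*^2<t_0,\ \omega^1_{t_0}=\omega^2_{t_0}\}$.
\end{theorem}

This is a variant of the uniqueness theorems of \cite{CM,BG}. We include it because the bounds of Theorem \ref{thm:reg} are not uniform in the sample point.

\begin{theorem}\label{thm:generic}
Let $0<\alpha<1$ and $\cX=\Hm$. There is a dense $G_\delta$ set of data $\omega_0\in\Hm$ for which the following holds. All approximations of $\omega_0$ driven by the same Brownian motions converge in $L^2(\Omega;\Hm)$, locally uniformly in time, to the same limit. The vanishing viscosity solution is therefore unique and adapted to the Brownian filtration, and it satisfies $T_*=0$ almost surely.
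\end{theorem}

Generic uniqueness is also known without noise, see Lions \cite{Lio} and Galeati \cite{Gal}, and we use the same kind of Baire argument. The assertion specific to the noise is $T_*=0$.

\section{Viscous approximations}\label{sec:visc}

Let $\nu>0$. Let $b$ be a progressively measurable, divergence-free field, bounded by a deterministic constant. Consider
\begin{equation}\label{eq:linear}
\rd\theta+b\cdot\nabla\theta\,\rd t+\sum_k\sigma_k\cdot\nabla\theta\,\rd W^k=(\kappa+\nu)\Delta\theta\,\rd t+g\,\rd t .
\end{equation}
This equation is coercive, because $\sum_k|\sigma_k\cdot\nabla\theta|^2=2\kappa|\nabla\theta|^2$. The variational theory \cite[Theorems 4.2.4 and 4.2.5]{LiuR} gives a unique solution in $L^2(\Omega;C_t(L^2)\cap L^2_t(H^1))$ on bounded time intervals, for adapted data in $L^2(\Omega;L^2)$ and sources in $L^2(\Omega;L^2_t(L^2))$. The source may also be a bounded linear function of $\theta$. The transport terms are divergences, so the same theory applies with $L^2\cap\Hm$ in place of $L^2$.

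Let $\Phi\in C^2$ be convex, with $\Phi(0)=\Phi'(0)=0$ and $\Phi''$ bounded. We mollify \eqref{eq:linear} in space, apply It\^o's formula, and remove the mollification using $\theta\in L^2_t(H^1)$. The It\^o correction is $\kappa\Phi''(\theta)|\nabla\theta|^2$. Hence
\begin{equation}\label{eq:chain}
\Phi(\theta)\text{ solves \eqref{eq:linear} in distributions, with source }\Phi'(\theta)g-\nu\Phi''(\theta)|\nabla\theta|^2 .
\end{equation}
The transport terms vanish after integration in space. Approximating $|y|^p$ by such functions $\Phi$, and letting $p\to\infty$ for the last case, we obtain the usual pathwise bounds
\begin{equation}\label{eq:Lp}
\|\theta_t\|_p\le\|\theta_s\|_p+\int_s^t\|g_{s'}\|_p\,\rd s',\qquad s\le t,\quad1\le p\le\infty .
\end{equation}
If $g=0$, then also $2\nu\int_0^\infty\|\nabla\theta\|_2^2\,\rd t\le\|\theta_0\|_2^2$, and non-negativity is preserved.

\begin{lemma}\label{lem:visc}
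For $\nu>0$ and $\omega_0\in L^1\cap L^\infty$, equation \eqref{eq:NS} has a unique adapted solution in $C_t(L^2)\cap L^2_t(H^1)$ such that $t\mapsto\|\omega_t\|_p$ is almost surely non-increasing for all $1\le p\le\infty$.
\end{lemma}

\begin{proof}
Consider the adapted processes $\zeta$ whose $L^1$ and $L^\infty$ norms do not exceed those of $\omega_0$. Map $\zeta$ to the solution $\theta$ of \eqref{eq:linear} with $b=K*\zeta$, $g=0$ and datum $\omega_0$. By \eqref{eq:Lp}, $\theta$ lies in the same set. The difference of two images solves \eqref{eq:linear} with source $-K*(\zeta^1-\zeta^2)\cdot\nabla\theta^2$. Since $\|K*\zeta\|_4\le C\|\zeta\|_{4/3}$, \eqref{eq:Lp} gives, pathwise,
\[
\sup_{t\le T}\|\theta^1_t-\theta^2_t\|_{4/3}\le C(T/\nu)^{1/2}\|\omega_0\|_2\,\sup_{t\le T}\|\zeta^1_t-\zeta^2_t\|_{4/3}.
\]
The map is a contraction for a small deterministic $T$, and the argument can be repeated with the same $T$.
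\end{proof}

For a viscous solution we write
\[
X_t=\|\omega_t\|_{H^{-\alpha}},\qquad\tau_\Lambda=\inf\{t\ge0:\|\omega_t\|_{H^{-2}}\ge\Lambda\}.
\]
No constant in Sections \ref{sec:energy}--\ref{sec:small} depends on $\nu$ or on $\|\omega_0\|_Y$.

\section{A priori estimates on the energy}\label{sec:energy}

\subsection{The contribution of the noise}

For a radial weight $\psi\ge0$, let $\Psi$ be the Fourier multiplier with symbol $\psi$, and set
\[
J_\psi(\theta)=\int\psi|\hat\theta|^2\rd n,\qquad F_\psi(n)=4\pi^2\int n\cdot\widehat Q(\xi)n\,\big(\psi(n)-\psi(n+\xi)\big)\,\rd\xi .
\]
The following balance is a pathwise form of Kraichnan's equation for the spectrum; compare \cite[Lemma 3.1]{GGM}.

\begin{lemma}\label{lem:balance}
Let $\theta$ solve \eqref{eq:linear}. Assume either that $\psi$ is bounded, or that $\psi=|n|^{-2}$ and $\theta$ is a solution in $L^2\cap\Hm$. Then
\[
\rd J_\psi(\theta)+\Big(\int F_\psi|\hat\theta|^2\rd n+2\nu J_\psi(\nabla\theta)\Big)\rd t=2\lan\Psi\theta,g-b\cdot\nabla\theta\ran\,\rd t+\mart .
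\]
\end{lemma}

\begin{proof}
We apply It\^o's formula. Since $2\kappa I=\int\widehat Q$,
\[
2\kappa\lan\Psi\theta,\Delta\theta\ran=-4\pi^2\iint\psi(n)\,n\cdot\widehat Q(\xi)n\,|\hat\theta(n)|^2\,\rd\xi\,\rd n .
\]
By the definition of $Q$, the It\^o correction is
\[
\sum_kJ_\psi(\diverg(\sigma_k\theta))=4\pi^2\iint\psi(n+\xi)\,(n+\xi)\cdot\widehat Q(\xi)(n+\xi)\,|\hat\theta(n)|^2\,\rd\xi\,\rd n .
\]
Both integrals are finite. Since $\widehat Q(\xi)\xi=0$, their sum is $-\int F_\psi|\hat\theta|^2\rd n$.
\end{proof}

\begin{lemma}\label{lem:weights}
The following bounds hold for all $n\neq0$.
\begin{enumerate}[(a)]
\item If $\psi=|n|^{-2}$, then $F_\psi\ge2\lan n\ran^{-2\alpha}$.
\item If $\psi=\min\{|n|^{-2},L^2\}$, then $F_\psi\ge2\lan n\ran^{-2\alpha}1_{|n|\ge1/L}$.
\item If $\psi=\lan rn\ran^{-2+2\alpha}$ with $0<r\le1$, then $F_\psi\ge c\,r^{2\alpha-2}\min\{r^2|n|^2,1\}$.
\end{enumerate}
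\end{lemma}

\begin{proof}
Let $\phi$ be the angle between $n$ and $\xi$, so that $n\cdot\widehat Q(\xi)n=\lan\xi\ran^{-2-2\alpha}|n|^2\sin^2\phi$. The measure $\frac2\pi\sin^2\phi\,\rd\phi$ on $[0,\pi]$ is the law of the polar angle on the unit sphere of $\R^4$. We therefore regard $\psi$ as a radial function on $\R^4$, and $n$ as a point of $\R^4$. If $A_\rho\psi(n)$ is the mean of $\psi$ over the sphere of $\R^4$ with center $n$ and radius $\rho$, then
\begin{equation}\label{eq:R4}
F_\psi(n)=4\pi^3|n|^2\int_0^\infty\rho\lan\rho\ran^{-2-2\alpha}\big(\psi(n)-A_\rho\psi(n)\big)\,\rd\rho .
\end{equation}
The integrand is non-negative whenever $\psi$ is superharmonic on $\R^4$.

(a) Newton's theorem gives $A_\rho\psi(n)=\max\{|n|,\rho\}^{-2}$. Keeping only $\rho\ge2|n|$, we get $F_\psi\ge\frac{3\pi^3}{2\alpha}\lan2n\ran^{-2\alpha}\ge2\lan n\ran^{-2\alpha}$.

(b) The weight is a minimum of superharmonic functions, so $F_\psi\ge0$. If $|n|\ge1/L$, then $\psi(n)$ is the same as in (a) and $A_\rho\psi(n)$ is not larger.

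(c) In $\R^4$ we compute
\[
-\Delta\psi=4(1-\alpha)r^2(2+\alpha r^2|n|^2)\lan rn\ran^{-6+2\alpha}\ge c\,r^2\lan rn\ran^{-4+2\alpha}.
\]
Let $R=\lan rn\ran/r\ge1$. If $|n'-n|\le R$, then $\lan rn'\ran\le2\lan rn\ran$. Hence $\psi(n)-A_\rho\psi(n)\ge c\rho^2r^2\lan rn\ran^{-4+2\alpha}$ for $\rho\le R$. Since $\int_0^R\rho^3\lan\rho\ran^{-2-2\alpha}\rd\rho\ge cR^{2-2\alpha}$, formula \eqref{eq:R4} gives $F_\psi\ge c\,r^{2\alpha}|n|^2\lan rn\ran^{-2}$.
\end{proof}

\subsection{The energy bound}

We write $\mathcal E_L$ for $J_\psi$ with $\psi=\min\{|n|^{-2},L^2\}$.

\begin{proposition}\label{prop:energy}
Let $\omega$ be a viscous solution of size $M$. For $\Lambda>0$ and $0<s<t$,
\begin{gather}
P\Big\{\sup_{t\ge0}\|\omega_t\|_\cX\ge\Lambda\Big\}+P\{\tau_\Lambda<\infty\}\le CM^2\Lambda^{-2},\label{eq:sup}\\
\E\int_s^tX_{s'}^2\,\rd s'\le CM^2(1+M)\log(2+t+1/s).\label{eq:X}
\end{gather}
If $\cX=\cM$, then also, for $L\ge1$,
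\begin{equation}\label{eq:cdi}
\E\,\mathcal E_L(\omega_t)\le2\pi M^2\log L+\pi\beta M^2\log\big(C(1+M+1/t)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\cX=\Hm$. The drift does not contribute to the energy, because $u\cdot(\nabla G*\omega)=0$. By Lemmas \ref{lem:balance} and \ref{lem:weights}(a), $\|\omega_t\|_{\Hm}^2+2\int_0^tX^2$ is a non-negative supermartingale. This proves \eqref{eq:sup} and \eqref{eq:X}.

Let $\cX=\cM$. Then $\|\omega_t\|_1\le M$, which gives \eqref{eq:sup} and $|\hat\omega_t|\le M$. For the weight of $\mathcal E_L$ we have
\[
\nabla\Psi\omega=4\pi^2\nabla G*\omega-V,\qquad\widehat V=2\pi in\,(|n|^{-2}-L^2)_+\,\hat\omega ,
\]
and $\|\nabla V\|_\infty\le CML^{-2}$. The symmetrization of Delort and Schochet \cite{Del,Sch} gives
\[
|\lan\Psi\omega,u\cdot\nabla\omega\ran|=\frac12\Big|\iint K(x-y)\cdot(V(x)-V(y))\,\omega(x)\omega(y)\,\rd x\,\rd y\Big|\le CM^3L^{-2}.
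\]
The frequencies $|n|<1/L$ contribute at most $\pi M^2L^{-2}$ to $X^2$. Set $y(t)=\E\,\mathcal E_L(\omega_t)$. The martingale in Lemma \ref{lem:balance} is square integrable, so Lemma \ref{lem:weights}(b) yields
\begin{equation}\label{eq:y}
y'\le-2\E X_t^2+CM^2(1+M)L^{-2}.
\end{equation}
For $N\ge1$, we split the frequencies at $1/L$ and $N$ and find
\[
y\le\pi M^2+2\pi M^2\log(LN)+2N^{2\alpha-2}\,\E X_t^2 .
\]
Define $z$ by $y=2\pi M^2(z+\log L+3/2)$, and let $w=e^{(2-2\alpha)z}$. When $z\ge0$, the choice $N=e^z$ gives $\E X_t^2\ge\pi M^2w$. Then \eqref{eq:y} becomes $z'\le-w+C(1+M)$. It follows that $w'\le-(1-\alpha)w^2$ whenever $w\ge C'(1+M)$, for a suitable $C'\ge1$. Therefore $w(t)\le C'(1+M)+\beta/t$, whatever the value of $w(0)$. This is \eqref{eq:cdi}. Integrating \eqref{eq:y} over $[s,t]$ with $L^2=1+t$ gives \eqref{eq:X}.
\end{proof}

\section{From small energy to bounded vorticity}\label{sec:split}

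\begin{proposition}\label{prop:split}
Let $0<\alpha<1$ and let $\omega$ be a viscous solution. Fix $t_0\ge0$, $\Lambda>0$, $0<H\le\min\{1,\Lambda^{-2}\}$ and $A\in\cF_{t_0}$. Let $\omega_{t_0}=\eta+\theta_0$, where $\theta_0\in L^2(\Omega;L^2\cap\Hm)$ is $\cF_{t_0}$-measurable.
\begin{enumerate}[(a)]
\item If $\|\eta\|_Y\le\Lambda/2$ on $A$, then
\[
P\big(A\cap\{\|\omega_{t_0+H}\|_Y>\Lambda\}\big)\le C\Lambda^{-1}H^{-\beta}\,\E[1_A\|\theta_0\|_{\Hm}].
\]
\item If $\|\omega_{t_0}\|_\infty\le\Lambda$ on $A$, then there is a random variable $Z\ge0$ with $\E Z\le CH^{-\beta}\E[1_A\|\theta_0\|_{\Hm}]$ such that, on $A\cap\{\tau_\Lambda=\infty\}$,
\[
\|\omega_{t_0+H}\|_p\le\|\eta\|_p+Z,\qquad p=2,\infty .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1:} \textit{The splitting.} Let $t_1=t_0+H$. For $t_0\le t<t_1$, set
\[
\lambda(t)=\frac a{t_1-t},\qquad N(t)=(2\lambda(t))^{\beta/2}\ge1,
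\]
so that $N^{2-2\alpha}=2\lambda$. Let $\theta$ solve \eqref{eq:linear} on $[t_0,t_1)$, with $b=u$, initial value $\theta_0$ and source $g=-\lambda P_N\theta$. Then $\zeta=\omega-\theta$ solves \eqref{eq:linear} with initial value $\eta$ and source $-g$. By \eqref{eq:Lp},
\begin{equation}\label{eq:zeta}
\|\zeta_t\|_p\le\|\eta\|_p+Z_t\quad(p=2,\infty),\qquad Z_t:=\int_{t_0}^t\|g_s\|_Y\,\rd s .
\end{equation}
Set $e_t=\|\theta_t\|_{\Hm}^2$. Since $\|P_N\theta\|_Y\le CN^2e^{1/2}$, we have
\begin{equation}\label{eq:g}
\|g_t\|_Y\le C(t_1-t)^{-1-\beta}e_t^{1/2}.
\end{equation}

\textbf{Step 2:} \textit{Decay of $\theta$.} Let $\Gamma(f)=\|f\|_\infty^2+\|f\|_{H^{-2}}$ and $\Gamma_t=\min\{\Gamma(\omega_t),\Gamma(\zeta_t)\}$. Lemmas \ref{lem:balance}, \ref{lem:weights}(a) and \ref{lem:drift} give
\[
\rd e\le\big(-\|\theta\|_{H^{-\alpha}}^2-2\lambda\|P_N\theta\|_{\Hm}^2+C\Gamma_te\big)\rd t+\mart .
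\]
For $|n|\ge N$ we have $\lan n\ran^{-2\alpha}\ge\frac12N^{2-2\alpha}|n|^{-2}=\lambda|n|^{-2}$. Thus $\rd e\le(C\Gamma_t-\lambda)e\,\rd t+\mart$, and
\[
e_t\,\Big(\frac H{t_1-t}\Big)^a\exp\Big(-C\int_{t_0}^t\Gamma_s\,\rd s\Big)
\]
is a non-negative supermartingale on $[t_0,t_1)$.

Let $S\in[t_0,t_1]$ be any stopping time such that
\begin{equation}\label{eq:S}
\Gamma_t\le\Lambda^2+\Lambda\quad\text{for }t_0\le t<S,\text{ on }A .
\end{equation}
Since $H(\Lambda^2+\Lambda)\le2$, we obtain, on $A$,
\begin{equation}\label{eq:decay}
\E[1_{t<S}\,e_t\mid\cF_{t_0}]\le C\Big(\frac{t_1-t}H\Big)^ae_{t_0}.
\end{equation}
Recall that $a/2=1+\beta$. By \eqref{eq:g}, \eqref{eq:decay} and the conditional Jensen inequality,
\begin{equation}\label{eq:Z}
\E[1_AZ_S]\le CH^{-\beta}\,\E[1_A\|\theta_0\|_{\Hm}].
\end{equation}
By \eqref{eq:decay} and Fatou's lemma, $\liminf_{t\uparrow t_1}e_t=0$ almost surely on $A\cap\{S=t_1\}$. As $\omega$ is continuous in $L^2$, on this event $\zeta_t\to\omega_{t_1}$ in distributions along a sequence of times. Then \eqref{eq:zeta} gives
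\begin{equation}\label{eq:end}
\|\omega_{t_1}\|_p\le\|\eta\|_p+Z_S\quad(p=2,\infty)\qquad\text{on }A\cap\{S=t_1\}.
\end{equation}

\textbf{Step 3:} \textit{Conclusion.} For (a), take $S=t_1\wedge\inf\{t:Z_t\ge\Lambda/2\}$. On $A$ we have $\|\zeta_t\|_Y\le\Lambda$ for $t<S$, so \eqref{eq:S} holds. On $A\cap\{Z_S<\Lambda/2\}$ we have $S=t_1$, and hence $\|\omega_{t_1}\|_Y\le\Lambda$ by \eqref{eq:end}. The claim follows from \eqref{eq:Z} and Markov's inequality.

For (b), take $S=t_0\vee(\tau_\Lambda\wedge t_1)$ and $Z=1_AZ_S$. Condition \eqref{eq:S} holds because $\|\omega_t\|_\infty$ is non-increasing.
\end{proof}

\begin{corollary}\label{cor:eventual}
Every viscous solution of size $M$ satisfies \eqref{eq:eventual}.
\end{corollary}

\begin{proof}
By \eqref{eq:X}, there is a deterministic $t_0\in[t/4,t/2]$ with
\[
\E X_{t_0}^2\le Ct^{-1}M^2(1+M)\log(2+t+1/t).
\]
Take $\eta=P_1\omega_{t_0}$ and $\theta_0=\omega_{t_0}-\eta$. Then
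\begin{equation}\label{eq:lowhigh}
\|\eta\|_Y+\|\theta_0\|_{\Hm}\le CX_{t_0}.
\end{equation}
The event $A=\{\|\eta\|_Y\le\Lambda/2\}$ satisfies $P(A^c)\le C\Lambda^{-1}\E X_{t_0}$. We apply Proposition \ref{prop:split}(a) with $H=1\wedge(t/2)$, and we use that $\|\omega_s\|_Y$ is non-increasing.
\end{proof}

\section{Bounds at small times}\label{sec:small}

In this section $\alpha<\alpha_*$ and $\gamma>\gamma_\alpha$. Fix $\vartheta\in(1/\gamma,1/\gamma_\alpha)$, and note that $\vartheta<1$. The inequality $\vartheta<1/\gamma_\alpha$ is equivalent to $\frac{2-\vartheta}{1+\alpha}-\frac\alpha{1-\alpha}>\vartheta$. We can therefore fix $\eps\in(0,1-\vartheta)$ with
\begin{equation}\label{eq:exponents}
\frac{2-\vartheta-\eps}{1+\alpha}-\frac{\alpha(1+\eps)}{1-\alpha}\ge\vartheta+\eps .
\end{equation}
Constants may now depend also on $\gamma,\vartheta,\eps$ and $M$.

\begin{proposition}\label{prop:step}
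There are $\Lambda_0\ge1$ and $C$ with the following property. Let $\omega$ be a viscous solution of size $M$. Let $\Lambda\ge\Lambda_0$, $h=\Lambda^{-\vartheta}$, $t\in[h,1]$ and $A=\{\|\omega_t\|_\infty\le\Lambda\}$. Then
\begin{align}
P\big(A\cap\{\|\omega_{t+2h}\|_2>\Lambda^a\}\big)&\le C\Lambda^{-1},\label{eq:stepL2}\\
P\big(A\cap\{\|\omega_{t+4h}\|_\infty>\tfrac78\Lambda\}\big)&\le C\Lambda^{-\eps/2}.\label{eq:stepLinf}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:X}, $\E\int_t^{t+4h}X_s^2\,\rd s\le C\log\Lambda$. Together with \eqref{eq:sup}, this shows that
\[
B=\Big\{\tau_\Lambda=\infty,\ \int_t^{t+4h}X_s^2\,\rd s\le\Lambda^\eps\Big\}
\]
satisfies $P(B^c)\le C\Lambda^{-\eps/2}$. We shall use Proposition \ref{prop:split}(b) twice, with $H=\Lambda^{-2}\le h$.

\textbf{Step 1:} \textit{A polynomial bound on the enstrophy.} Choose a deterministic $t_0\in[t,t+h]$ with $\E X_{t_0}\le C(h^{-1}\log\Lambda)^{1/2}\le C\Lambda$, and split $\omega_{t_0}$ as in \eqref{eq:lowhigh}. On $A\cap\{\tau_\Lambda=\infty\}$, Proposition \ref{prop:split}(b) gives $\|\omega_{t+2h}\|_2\le CX_{t_0}+Z$. The right-hand side has expectation at most $C\Lambda^{2\beta+1}=C\Lambda^{a-1}$. This and \eqref{eq:sup} prove \eqref{eq:stepL2}. Let
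\[
A_1=A\cap\{\|\omega_{t+2h}\|_2\le\Lambda^a\}\in\cF_{t+2h}.
\]

\textbf{Step 2:} \textit{A balance for the truncations.} Let $\Phi(y)=\Lambda^{-2}(y-\Lambda/2)_+^3$, and let $f$ be either of $f^\pm=\Phi(\pm\omega)$. Define $r\le1$ by $r^{2\alpha-2}=\Lambda^{1+\eps}$. Take $\psi=\lan rn\ran^{-2+2\alpha}$, write $J=J_\psi$, and set
\[
D_r(f)=\int\min\{r^2|n|^2,1\}\,|\hat f|^2\,\rd n .
\]
The multiplier $\Psi$ has a non-negative kernel, by \eqref{eq:mixture}.

Since $\omega$ is bounded, \eqref{eq:chain} applies. Thus $f\ge0$ belongs to $C_t(L^2)\cap L^2_t(H^1)$ and solves \eqref{eq:linear} with $b=u$ and a non-positive source in $L^1_{t,x}$. We convolve $f$ with the Gaussian of symbol $e^{-\rho^2|n|^2}$ and apply It\^o's formula to $J$. This gives the balance of Lemma \ref{lem:balance} for the weight $\psi_\rho=\psi e^{-2\rho^2|n|^2}$. The kernel of this weight is non-negative, so the source contributes a non-positive term, which we drop. We then let $\rho\to0$. All remaining terms converge by dominated convergence, since $\psi_\rho\le1$ and $|F_{\psi_\rho}|\le C|n|^2$. With Lemma \ref{lem:weights}(c), we get
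\[
\rd J(f)\le\big(-c\Lambda^{1+\eps}D_r(f)+2|\lan\Psi f,u\cdot\nabla f\ran|\big)\rd s+\mart .
\]
On $A$ and for $t\le s<\tau_\Lambda$, Lemma \ref{lem:comm} bounds the drift term by $C\Lambda\log\Lambda\;D_r(f)$. If $\Lambda_0$ is large, we conclude that, on $A$ and for such $s$,
\begin{equation}\label{eq:Jf}
\rd J(f)\le-c\Lambda^{1+\eps}D_r(f)\,\rd s+\mart .
\end{equation}

\textbf{Step 3:} \textit{Decay of the truncations.} Call a time $s$ good if $X_s^2\le2\Lambda^{\vartheta+\eps}$. On $B$, the good times fill at least half of $[t+2h,t+3h]$. On $A$ and at a good time, Lemma \ref{lem:poincare} applies with
\[
\ell=\max\big\{r,\ C_1\Lambda^{-\frac{2-\vartheta-\eps}{2(1+\alpha)}}\big\},
\]
for a suitable $C_1$; note that $\ell\le1$ for large $\Lambda$. It gives $J(f)\le\|f\|_2^2\le C(\ell/r)^2D_r(f)$. By \eqref{eq:exponents},
\[
\Lambda^{1+\eps}\frac{r^2}{\ell^2}=\frac{r^{2\alpha}}{\ell^2}\ge c\min\Big\{\Lambda^{1+\eps},\ \Lambda^{\frac{2-\vartheta-\eps}{1+\alpha}-\frac{\alpha(1+\eps)}{1-\alpha}}\Big\}\ge c\Lambda^{\vartheta+\eps}.
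\]
By \eqref{eq:Jf}, the process
\[
1_{A_1}J(f_s)\exp\Big(c\Lambda^{\vartheta+\eps}\int_{t+2h}^s1_{\{s'\text{ is good}\}}\,\rd s'\Big),\qquad s\ge t+2h,
\]
stopped at $\tau_\Lambda\vee(t+2h)$, is a non-negative supermartingale. Its initial value is at most $\Lambda^{2a}$, because $f\le|\omega|$ on $A$. Therefore
\begin{equation}\label{eq:tiny}
\E\big[1_{A_1\cap B}\,J(f^\pm_{t+3h})\big]\le\Lambda^{2a}e^{-c\Lambda^\eps}.
\end{equation}

\textbf{Step 4:} \textit{Removal of the remainder.} Let $w^\pm=(\pm\omega_{t+3h}-\frac34\Lambda)_+$ and $w=w^+-w^-$. Then $|\omega_{t+3h}-w|\le\frac34\Lambda$ and $0\le w^\pm\le16f^\pm_{t+3h}$. Since $\lan n\ran^{-2}\le\psi$ and the kernel of $\Psi$ is non-negative,
\[
\|w^\pm\|_{H^{-1}}^2\le J(w^\pm)\le256\,J(f^\pm_{t+3h}).
\]
Let $A_2=A\cap\{\|w\|_{H^{-1}}\le\Lambda^{-2\beta}\}\in\cF_{t+3h}$. By \eqref{eq:stepL2}, \eqref{eq:tiny} and the bound on $P(B^c)$, we have $P(A\setminus A_2)\le C\Lambda^{-\eps/2}$.

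We apply Proposition \ref{prop:split}(b) at time $t+3h$, on the event $A_2$, with $\theta_0=w-P_1w$ and $\eta=\omega_{t+3h}-w+P_1w$. On $A_2$ we have $\|\eta\|_\infty\le\frac34\Lambda+C$ and $\|\theta_0\|_{\Hm}\le C\Lambda^{-2\beta}$. Hence $\E Z\le C$, and
\[
\|\omega_{t+4h}\|_\infty\le\tfrac34\Lambda+C+Z\qquad\text{on }A_2\cap B .
\]
Markov's inequality now gives \eqref{eq:stepLinf}.
\end{proof}

\begin{corollary}\label{cor:instant}
Every viscous solution of size $M$ satisfies \eqref{eq:instant}.
\end{corollary}

\begin{proof}
Let $q=8/7$ and $\bar C=4/(q^\vartheta-1)\ge1$. Take $\Lambda\ge\Lambda_0$ so large that $\bar C\Lambda^{-\vartheta}\le1$. For $i\ge0$, set
\[
\Lambda_i=q^i\Lambda,\qquad h_i=\Lambda_i^{-\vartheta},\qquad t_i=\bar Ch_i,\qquad E_i=\{\|\omega_{t_i}\|_\infty\le\Lambda_i\}.
\]
Then $t_i\in[h_i,1]$ and $t_i+4h_i=t_{i-1}$. By \eqref{eq:stepLinf}, $P(E_i\setminus E_{i-1})\le C\Lambda_i^{-\eps/2}$. Moreover $P(E_i)=1$ as soon as $\Lambda_i\ge\|\omega_0\|_\infty$. Hence
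\[
P(E_0^c)\le\sum_{i\ge1}P(E_i\setminus E_{i-1})\le C\Lambda^{-\eps/2},
\]
and this bound does not depend on $\|\omega_0\|_\infty$. Combining it with \eqref{eq:stepL2}, we find that, at time $t=(\bar C+2)\Lambda^{-\vartheta}$,
\[
P\{\|\omega_t\|_\infty>\Lambda\}+P\{\|\omega_t\|_2>\Lambda^a\}\le C\Lambda^{-\eps/2}.
\]
Every small $t$ is of this form, and $\Lambda\le t^{-\gamma}$ for small $t$ because $\gamma\vartheta>1$. Both norms are non-increasing in time. We obtain \eqref{eq:instant} for small $t$ with $\delta=\eps/(2\vartheta)$, and for all $t\le1$ after enlarging $C$.
\end{proof}

\section{Weak existence and regularity of the limit}\label{sec:existence}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
We follow the compactness scheme of \cite[Sections 5 and 6]{CM}, with a weight in time to allow for infinite initial energy.

\textbf{Step 1:} \textit{Tightness.} For a viscous solution and a test function $\varphi$,
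\[
|\lan u\omega,\nabla\varphi\ran|\le C\|D^2\varphi\|_\infty\|\omega\|_\cX^2 .
\]
For $\cX=\Hm$ this follows from $\diverg(u\omega)=\curl\diverg(u\otimes u)$, and for $\cX=\cM$ from symmetrization. Moreover
\[
\sum_k\|\diverg(\sigma_k\omega)\|_{H^{-4}}^2\le C\int\big(\lan\cdot\ran^{-6}*\lan\cdot\ran^{-2-2\alpha}\big)|\hat\omega|^2\rd n\le C\|\omega\|_{H^{-1-\alpha}}^2\le C\|\omega\|_\cX^2 .
\]
By \eqref{eq:sup}, the variables $\sup_t\|\omega^j_t\|_\cX$ are bounded in probability. We stop when this norm is large, and apply the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion. It follows that $\omega^j$ is bounded in probability in $C^{1/4}([0,T];H^{-4})$ for each $T$. The theorems of Rellich and Arzel\`a--Ascoli give tightness in $C([0,\infty);H^{-5}_{loc})$.

\textbf{Step 2:} \textit{Strong convergence of the velocity.} If $\cX=\cM$, then $\|P_1u\|_\infty\le CM$, and so $\|u\|_{L^2(B_R)}^2\le C_R(M^2+\mathcal E_1(\omega))$. In both cases, Proposition \ref{prop:energy} shows that
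\[
\Theta^j_{T,R}=\int_0^T\Big(t^{-1/2}\|u^j_t\|_{L^2(B_R)}^2+t\,\|\omega^j_t\|_{H^{-\alpha}}^2\Big)\rd t
\]
has expectation bounded uniformly in $j$. We apply Skorokhod's theorem, along a subsequence, to $\omega^j$, the Brownian motions, and the real variables $\sup_t\|\omega_t^j\|_\cX$, $\|\omega^j\|_{C^{1/4}([0,T];H^{-4})}$ and $\Theta^j_{T,R}$, for $T,R\in\mathbb N$. We may thus assume that all of them converge almost surely. The limit $\omega$ is then continuous in $H^{-4}$ and bounded in $\cX$. For each $t$, $\omega^j_t\to\omega_t$ weakly in $\Hm$, or weakly-$*$ in $\cM$.

Let $\rho_\ell$ be a smooth, compactly supported mollifier at scale $\ell\le1$. Then $\rho_\ell*u^j\to\rho_\ell*u$ pointwise and boundedly. If $\cX=\cM$, this uses that $\rho_\ell*K$ is continuous and vanishes at infinity. By Plancherel's identity,
\[
\|u^j-\rho_\ell*u^j\|_2\le C\ell^{1-\alpha}\|\omega^j\|_{H^{-\alpha}}.
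\]
Since $\sup_j\Theta^j_{T,R}<\infty$, we get $u^j\to u$ in $L^2([s,T]\times B_R)$ for each $s>0$. Also $\int_0^s\|u^j\|_{L^2(B_R)}^2\rd t\le s^{1/2}\Theta^j_{T,R}$. Hence $u^j\to u$ in $L^2([0,T]\times B_R)$, almost surely.

\textbf{Step 3:} \textit{The limit equation.} Independence of the Brownian increments from the past of $(\omega^j,(W^k)_k)$ is preserved in the limit. So the limits $W^k$ are Brownian motions for the augmented filtration generated by $(\omega,(W^k)_k)$. The nonlinear term converges by Step 2. By \eqref{eq:integrand} applied to $\omega^j-\omega$, the stochastic integrands converge almost surely in $L^2([0,T];\ell^2)$. Convergence of the integrands in this space, together with uniform convergence of the Brownian motions, implies convergence in probability of the stochastic integrals \cite[Lemma 2.1]{DGT}. The other terms are linear, and the viscous term tends to zero.
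\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
For $p=2,\infty$, the functional $\omega\mapsto\sup_{s\ge t}\|\omega_s\|_p$ is lower semicontinuous on $C([0,\infty);H^{-5}_{loc})$. The events in \eqref{eq:eventual} and \eqref{eq:instant} are therefore given by open sets, and Corollaries \ref{cor:eventual} and \ref{cor:instant} pass to the limit. The almost sure statement in (i) follows because $\sup_{s\ge t}\|\omega_s\|_Y$ is non-increasing in $t$. The one in (ii) follows from the Borel--Cantelli lemma along $t=2^{-i}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vortex}]
Let $\mu^j=\omega^j/M\ge0$. We test its equation with $1$, $x$ and $|x|^2$. A cutoff argument justifies this, because $u^j$ and $\sum_k|\sigma_k|^2$ are bounded. The nonlinear term vanishes in all three cases, since $K$ is odd and $K(z)\cdot z=0$. Thus $\mu^j_t$ is a probability density, and
\[
\frac{\rd}{\rd t}\E\int|x|^2\mu^j_t=4(\kappa+\nu_j),\qquad\rd\int x\,\mu^j_t=\sum_k\lan\mu^j_t,\sigma_k\ran\,\rd W^k .
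\]
Let $V(\mu)=\iint|x-y|^2\mu(\rd x)\mu(\rd y)=2\int|x|^2\mu-2|\int x\,\mu|^2$ and $v_j(t)=\E V(\mu^j_t)$. By \eqref{eq:noise} and Jensen's inequality,
\[
v_j'=8\nu_j+2\E\iint\tr\big(Q(0)-Q(x-y)\big)\mu^j_t(\rd x)\mu^j_t(\rd y)\le8\nu_j+Cv_j^\alpha .
\]
Since $v_j(0)\to0$, comparison gives $\limsup_jv_j(t)\le Ct^\beta$. The bound on the second moments prevents loss of mass, so $\mu_t$ is almost surely a probability measure. Fatou's lemma gives $v:=\E V(\mu_t)\le Ct^\beta$.

By \eqref{eq:cdi} and lower semicontinuity,
\[
\E\,\mathcal E_1(\mu_t)\le\pi\beta\log(1/t)+C(\alpha,M).
\]
Hence $\mu_t\in H^{-1}$ almost surely, so $\mu_t$ has no atoms and $v>0$. From $|\hat\mu_t(n)|^2\ge1-2\pi^2|n|^2V(\mu_t)$ we get, for $N\ge1$,
\[
\E\,\mathcal E_1(\mu_t)\ge2\pi\log N-2\pi^3N^2v .
\]
If $v<1$, the choice $N=v^{-1/2}$ gives $\log(1/v)\le\beta\log(1/t)+C(\alpha,M)$. This is the lower bound. If $v\ge1$, there is nothing to prove.
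\end{proof}

\section{Uniqueness}\label{sec:uniq}

We first derive an energy inequality for the difference $\theta=\omega^1-\omega^2$ of two solutions driven by the same noise, with viscosities $\nu_1,\nu_2\ge0$. We work on a stochastic interval on which $\|\omega^i\|_Y$ and $\|u^i\|_\infty$ are bounded by a deterministic constant. We assume that initially $\theta\in L^2(\Omega;\Hm)$. With $v=K*\theta$,
\[
\rd\theta+\diverg(u^2\theta+v\omega^1)\,\rd t+\sum_k\diverg(\sigma_k\theta)\,\rd W^k=\big((\kappa+\nu_1)\Delta\theta+(\nu_1-\nu_2)\Delta\omega^2\big)\rd t .
\]
Each term is a first or second derivative of a field bounded in $L^2$. Hence $P_1\theta$ is a square integrable It\^o process in $\Hm$, and $\theta$ is square integrable in $L^2\cap\Hm$ on bounded time intervals. We may therefore use It\^o's formula \cite[Theorem 4.2.5]{LiuR} in the triple $L^2\cap\Hm\subset\Hm\subset(L^2\cap\Hm)^*$. The noise terms are computed as in Lemma \ref{lem:balance}. The term containing $v\omega^1$ vanishes, because $v\cdot(\nabla G*\theta)=0$. By Lemmas \ref{lem:weights}(a) and \ref{lem:drift},
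\begin{equation}\label{eq:diff}
\rd\|\theta\|_{\Hm}^2\le C\Big(\Gamma(\omega^2)\|\theta\|_{\Hm}^2+|\nu_1-\nu_2|\,\|\omega^2\|_2\|\theta\|_2\Big)\rd t+\mart .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Let
\[
S_R=\inf\Big\{t\ge t_0:\max_{i=1,2}\big(\|\omega^i_t\|_Y+\|u^i_t\|_\infty\big)>R\Big\}.
\]
We apply \eqref{eq:diff} with $\nu_1=\nu_2=0$, on the event $\{\omega^1_{t_0}=\omega^2_{t_0}\}\in\cF_{t_0}$. Gr\"onwall's lemma gives $\omega^1=\omega^2$ on $[t_0,S_R)$. Since $\|u\|_\infty\le C(\|\omega\|_\infty+\|\omega\|_\cX)$, on $\{T_*^1\vee T_*^2<t_0\}$ we have $S_R=\infty$ for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The set $\mathcal D=L^1\cap L^\infty\cap\Hm$ is dense in $\Hm$. For $\eta\in\mathcal D$, let $\omega^{\eta,\nu}$ be the viscous solution with datum $\eta$ and viscosity $\nu$. Given $\eta\in\mathcal D$ and an integer $m\ge1$, there is $\rho(\eta,m)>0$ such that, for all $\nu>0$ and all $\eta'\in\mathcal D$ with $\|\eta'-\eta\|_{\Hm}<\rho(\eta,m)$,
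\begin{equation}\label{eq:open}
P\big\{\|\omega^{\eta',\nu}_{1/m}\|_Y>2\|\eta\|_Y+1\big\}\le\frac1m,\qquad\sup_{t\le m}\E\|\omega^{\eta',\nu}_t-\omega^{\eta,\nu}_t\|_{\Hm}^2\le\frac1m .
\end{equation}
The first bound follows from Proposition \ref{prop:split}(a), with $t_0=0$, $\Lambda=2\|\eta\|_Y+1$ and $H=\min\{1/m,\Lambda^{-2}\}$. The second follows from \eqref{eq:diff} with $\omega^2=\omega^{\eta,\nu}$. By Baire's theorem,
\[
\bigcap_{m\ge1}\ \bigcup_{\eta\in\mathcal D}\big\{\omega_0\in\Hm:\|\omega_0-\eta\|_{\Hm}<\rho(\eta,m)\big\}
\]
is a dense $G_\delta$ set. Let $\omega_0$ belong to it, and let $(\omega^j)$ be an approximation of $\omega_0$. For each $m$ there is $\eta$ such that \eqref{eq:open} holds with $\eta'=\omega^j_0$ for all large $j$.

The first bound passes to the limit as in the proof of Theorem \ref{thm:reg}, and gives $P\{T_*>1/m\}\le1/m$. Hence $T_*=0$ almost surely. By \eqref{eq:diff} we also have
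\[
\sup_{t\le m}\E\|\omega^{\eta,\nu}_t-\omega^{\eta,\nu'}_t\|_{\Hm}^2\le C(\eta,m)|\nu-\nu'| .
\]
With the second bound in \eqref{eq:open}, this shows that $(\omega^j)$ is Cauchy in $L^2(\Omega;\Hm)$, locally uniformly in time. Interlacing two approximations shows that they have the same limit. This limit is adapted to the Brownian filtration, and it determines the joint law of any vanishing viscosity solution and its noise.
\end{proof}

\appendix
\section{Technical lemmas}

Let $S_0+\sum_{i\ge0}\Delta_i$ be a smooth Littlewood--Paley decomposition \cite[Chapter 2]{BCD}. If $b=K*\zeta$, then $\nabla b$ is obtained from $\zeta$ by a homogeneous multiplier of order zero, smooth away from the origin. Therefore
\begin{equation}\label{eq:LP}
\|S_0\nabla b\|_\infty\le C\|\zeta\|_{H^{-2}},\qquad2^i\|\Delta_ib\|_\infty+\|\Delta_i\nabla b\|_\infty\le C\|\zeta\|_\infty .
\end{equation}
We write $\delta_zf=f(\cdot+z)-f$, and we recall that $\Gamma(\zeta)=\|\zeta\|_\infty^2+\|\zeta\|_{H^{-2}}$. The first lemma rests on the classical relative energy identity, which was used for \eqref{eq:main} in \cite{BG}.

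\begin{lemma}\label{lem:drift}
Let $\omega\in Y\cap\cX$, $u=K*\omega$ and $\theta\in L^2\cap\Hm$. Then
\[
2|\lan\theta,\diverg(u\theta)\ran_{\Hm}|\le\|\theta\|_{H^{-\alpha}}^2+C\min\{\Gamma(\omega),\Gamma(\omega-\theta)\}\,\|\theta\|_{\Hm}^2 .
\]
\end{lemma}

\begin{proof}
Let $w=\nabla G*\theta\in H^1$. Let $\zeta$ be either $\omega$ or $\omega-\theta$, and let $b=K*\zeta$. We have $(K*\theta)\cdot w=0$ and $\theta w=\frac12\nabla|w|^2-\diverg(w\otimes w)$. For both choices of $\zeta$, it follows that
\[
-\frac1{4\pi^2}\lan\theta,\diverg(u\theta)\ran_{\Hm}=\int\theta\,u\cdot w=\int\theta\,b\cdot w=\int\nabla b:w\otimes w .
\]
By Plancherel's identity, $\|\delta_zw\|_2\le C(|z|+|z|^{1-\alpha})\|\theta\|_{H^{-\alpha}}$. Also $\|\delta_z(w\otimes w)\|_1\le2\|w\|_2\|\delta_zw\|_2$. Let $\tilde\Delta_i$ be a slightly larger annular projection, with $\tilde\Delta_i\Delta_i=\Delta_i$. Its kernel has mean zero and is concentrated at scale $2^{-i}$, so
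\[
\|\tilde\Delta_i(w\otimes w)\|_1\le C2^{-i(1-\alpha)}\|\theta\|_{\Hm}\|\theta\|_{H^{-\alpha}}.
\]
Summing over $i$ and using \eqref{eq:LP}, we get
\[
\Big|\int\nabla b:w\otimes w\Big|\le C\|\zeta\|_{H^{-2}}\|\theta\|_{\Hm}^2+C\|\zeta\|_\infty\|\theta\|_{\Hm}\|\theta\|_{H^{-\alpha}}.
\]
Young's inequality concludes the proof.
\end{proof}

For the next two lemmas, recall that $D_r(f)=\int\min\{r^2|n|^2,1\}|\hat f|^2\rd n$. By Plancherel's identity,
\begin{equation}\label{eq:increment}
\|\delta_zf\|_2^2\le C(1+|z|^2/r^2)\,D_r(f).
\end{equation}

\begin{lemma}\label{lem:comm}
Let $\omega\in L^1\cap L^\infty$ satisfy $\|\omega\|_\infty\le\Lambda$ and $\|\omega\|_{H^{-2}}\le\Lambda$, and let $u=K*\omega$. Let $\psi=\lan rn\ran^{-2+2\alpha}$ with $0<r\le1$. For all $f\in H^1$,
\[
|\lan\Psi f,u\cdot\nabla f\ran|\le C\Lambda\log(e/r)\,D_r(f).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:LP}, $\|\delta_zu\|_\infty\le C\Lambda|z|\log(e+1/|z|)$. Let $p_\rho$ be the Gaussian with Fourier transform $e^{-\rho^2|n|^2}$. Since $\nabla p_\rho$ is odd and $\diverg u=0$, we have the identity of Duchon--Robert type \cite{DR}
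\[
\lan p_\rho*f,u\cdot\nabla f\ran=\frac14\iint\nabla p_\rho(x-y)\cdot(u(x)-u(y))\,|f(x)-f(y)|^2\,\rd x\,\rd y .
\]
By \eqref{eq:increment}, its absolute value is at most $C\Lambda\log(e+1/\rho)(1+\rho^2/r^2)D_r(f)$. The weight is a mixture of Gaussians: for some $c_\alpha>0$,
\begin{equation}\label{eq:mixture}
\lan rn\ran^{-2+2\alpha}=c_\alpha\int_0^\infty e^{-sr^2|n|^2}\,e^{-s}s^{-\alpha}\,\rd s .
\end{equation}
We take $\rho=r\sqrt s$ and integrate in $s$.
\end{proof}

\begin{lemma}\label{lem:poincare}
There is $c_0=c_0(\alpha)>0$ with the following property. Let $0<r\le\ell\le1$, $\|\omega\|_\infty\le\Lambda$ and $\|\omega\|_{H^{-\alpha}}\le c_0\Lambda\ell^{1+\alpha}$. If $f\in L^2$ vanishes on $\{\omega\le\Lambda/2\}$, then
\[
\|f\|_2^2\le C(\ell/r)^2D_r(f).
\]
\end{lemma}

\begin{proof}
Let $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$, where $\rho$ is a smooth probability density supported in $B_1$. Since $\|\rho_\ell\|_{H^\alpha}\le C\ell^{-1-\alpha}$, we have $\rho_\ell*\omega\le\Lambda/4$ if $c_0$ is small. Let $\chi=\rho_\ell*1_{\{\omega\le\Lambda/2\}}$. Then $\rho_\ell*\omega\ge(1-\chi)\Lambda/2-\chi\Lambda$, and so $\chi\ge1/6$ everywhere. Consequently
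\[
\tfrac16f(x)^2\le\int\rho_\ell(z)\,|f(x)-f(x-z)|^2\,\rd z .
\]
We integrate in $x$ and use \eqref{eq:increment}.
\end{proof}

\end{document}
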